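\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\Dbar}{\overline D}
\newcommand{\B}{\mathcal B}
\newcommand{\n}{\mathcal N}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\writhe}{wr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Boundary gluing of minimal discs]{Boundary gluing of minimal discs in hyperbolic four-space and the HOMFLYPT polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{minimal discs; asymptotically hyperbolic; gluing; knots.}
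\subjclass[2020]{Primary 53A10; Secondary 57K14, 58E12}

\begin{abstract}
We show that the signed count of the minimal discs in hyperbolic four-space that span a knot in the ideal boundary, graded by self-intersection number, is the HOMFLYPT polynomial of the knot with its second variable set to zero. This is the genus zero case of a conjecture of Fine.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Counting the solutions of a geometric boundary value problem, with signs, often gives a number that depends only on the topology of the boundary data. For minimal discs in four dimensions the count can be refined as follows. Let $K$ be a smooth knot in $S^3$, regarded as the ideal boundary of hyperbolic space $\h^4$. An immersed minimal disc $X$ spanning $K$ has a Morse index $\ind X$ and an algebraic number $d(X)$ of double points. When there are finitely many such discs, all nondegenerate, we may form the Laurent polynomial
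\begin{equation}\label{count}
N(K)=\sum_X(-1)^{\ind X}\,a^{2d(X)}.
\end{equation}

The existence and boundary regularity of minimal surfaces with ideal boundary were studied in \cite{An,Lin}. Degree theories which count minimal surfaces were developed in \cite{Tr,W} for finite boundaries and in \cite{AM} for ideal boundaries in $\h^3$. Fine \cite{F} introduced the grading by $d$. Using holomorphic curves in the twistor space of $\h^4$, he proved that for generic $K$ there are finitely many minimal discs, and that a signed count of those with given $d$ is a knot invariant. He conjectured that the counts of minimal surfaces of given genus and self-intersection number are the coefficients of the HOMFLYPT polynomial $P_K(a,\mathsf z)$. The discs should account for
\[
p_K(a):=P_K(a,0).
\]
The evidence consists of explicit minimal annuli spanning Hopf links \cite{Ng} and recent numerical constructions of discs for a range of knots \cite{SU}. As far as we know, the count has not been determined for any nontrivial knot.

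In this paper we prove that $N(K)=p_K$ for all knot types. The idea comes from the asymptotic gluing of Isenberg, Lee and Stavrov Allen \cite{ILS}, which follows Mazzeo and Pacard \cite{MP}. There, two solutions of an elliptic problem are joined at points of the ideal boundary. The result is a boundary connected sum that is close to the original solutions away from the neck, and uniform estimates are proved by examining every possible blow-up limit. We find that the same operation governs minimal discs. When two strands of a knot pass through each other, the discs that appear or disappear are boundary connected sums of discs spanning the two components of the smoothed crossing. Counting these sums gives the skein relation of $p_K$. To make the gluing finite dimensional, we first flatten the knot onto a multiply covered circle. The minimal discs then become branched covers of a disc, and the connected sum joins two covers along a short slit at the boundary.

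The principle that wall crossing in a curve count yields the HOMFLYPT skein relation is due to Ekholm and Shende \cite{ES}, who established it for holomorphic curves with Lagrangian boundary. We use none of their results.

We do not treat surfaces of positive genus. Also, Fine obtains his signs by orienting a determinant line, whereas we use the parity of the Morse index, as in \cite{W}; we have not compared the two conventions. For this reason we prove directly that \eqref{count} is an invariant.

Section \ref{prelim} collects definitions and classical facts, and Section \ref{main} states the theorem. In Section \ref{invariance} we prove invariance and show that the count is unchanged when the boundary is moved from infinity into Euclidean space. In Section \ref{thin} we use blow-up analysis to reduce the count for a thin braid to a count of branched covers. The gluing is carried out in Section \ref{gluing}, where the proof is completed. Section \ref{concl} has some closing remarks.

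\section{Preliminaries}\label{prelim}

\subsection{Minimal discs with ideal boundary}
We take $\h^4$ to be the Poincar\'e ball in $\R^4=\C^2$, with the complex orientation.

\begin{definition}
A \emph{minimal disc spanning} a smooth knot $K\subset S^3$ is a proper branched minimal immersion $X$ of an open disc into $\h^4$, up to reparametrization, with the following property. Near $S^3$ the map $X$ is an embedding, and the closure of its image is a $C^1$ surface with boundary $K$, transverse to $S^3$.
\end{definition}

For an immersed minimal surface in a space of constant curvature $\kappa$, the Jacobi operator on normal fields is $L=\Delta^\perp+2\kappa+\mathcal A$, where $0\le\mathcal A\le|A|^2$ and $A$ is the second fundamental form. The index is the maximal dimension of a space of compactly supported normal fields on which $-L$ is negative definite. The disc is \emph{nondegenerate} if $L$ has no $L^2$ kernel. The number $d(X)$ is the signed number of double points of a small generic perturbation of $X$.

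We call $K$ \emph{regular} if every minimal disc spanning it is immersed and nondegenerate. This is the generic situation \cite{F}, although no proof below uses that fact.

\subsection{Minimal discs with finite boundary}\label{finite}
Let $M$ be $\R^4$ or $\h^4$, and let $D\subset\C$ be the unit disc. A minimal disc spanning a smooth oriented knot $\Gamma\subset M$ is a conformal harmonic map $X\colon\Dbar\to M$ which parametrizes $\Gamma$ monotonically on $\partial D$, taken modulo M\"obius transformations. We call $\Gamma$ \emph{regular} if every such disc is immersed on $\Dbar$, has no double point on $\partial D$, and is nondegenerate for the Dirichlet problem.

A knot is \emph{extreme} if it lies on the boundary of a compact, smooth, strictly convex domain. This is an open condition. By the maximum principle and the Hopf lemma, a minimal disc spanning an extreme knot has no branch point or double point on $\partial D$.

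Let $\Theta(\Gamma,p)$ be the length of the radial projection of $\Gamma$ to the unit tangent sphere at a point $p\notin\Gamma$. Then
\begin{equation}\label{area}
\Area\big(X\cap B_R(p)\big)\le\Theta(\Gamma,p)\cdot
\begin{cases}\cosh R-1,&M=\h^4,\\ R^2/2,&M=\R^4.\end{cases}
\end{equation}
In $\h^4$ this is the first variation formula for the field $(\cosh\min(\rho,R)-1)\,\partial_\rho/\sinh\rho$, where $\rho$ is the distance from $p$. Indeed, the tangential divergence of this field is at least $1$ in $B_R(p)$ and nonnegative outside. The Euclidean case is the same, and there $\Theta(\Gamma,p)$ is at most the total curvature of $\Gamma$ \cite{EWW}.

We use the following classical facts; see \cite{DHT,HH}.
\begin{itemize}
\item[(P1)] Suppose that $\Gamma_j\to\Gamma$ smoothly, and that the ambient metrics, of constant nonpositive curvature, converge. Then minimal discs spanning $\Gamma_j$, normalized by a three-point condition, subconverge smoothly on $\Dbar$. The same holds for finitely differentiable curves, with a loss of derivatives.
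\item[(P2)] Consider conformal harmonic maps of a half-disc into $\R^4$, uniformly bounded and with uniformly bounded energy. Suppose they send the diameter monotonically into arcs which are graphs over lines, with uniform bounds on all derivatives. Then all derivatives of the maps are uniformly bounded on any smaller concentric half-disc.
\end{itemize}
By (P1) and the implicit function theorem, a regular knot spans finitely many minimal discs, so \eqref{count} defines $N(\Gamma)$. Moreover, regularity and the value of $N$ persist under small changes of the curve and of the curvature.

We also need to compare the energy $E$ with the area, as in \cite{EM}. Let $X$ be a minimal disc, and let $f$ be the monic polynomial vanishing on its branch divisor. Then $X_z=fe$, where $e$ is a nowhere zero holomorphic null section of $X^*TM\otimes\C$. Write a vector field along $X$ as $V=W+\xi e+\bar\xi\bar e$, with $W$ normal, and put $\eta=(\nabla_ze)^\perp$. The Hopf differential $q=\langle X_z,X_z\rangle$ has variation
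\begin{equation}\label{dq}
\delta q=2fg,\qquad g=|e|^2\partial_z\bar\xi-\langle W,\eta\rangle .
\end{equation}
Where $X$ is immersed, the energy density exceeds the area density by $|q|^2/|X_z|^2+O(|q|^4)$. So for variations supported there and keeping the boundary on $\Gamma$,
\begin{equation}\label{second}
\delta^2E(V)=\delta^2\Area(W)+8\int_D|g|^2/|e|^2 .
\end{equation}

\begin{lemma}\label{index}
At an immersed minimal disc, the energy of the harmonic extension, as a function of the boundary parametrization modulo M\"obius transformations, has the same index and nullity as $-L$.
\end{lemma}

\begin{proof}
Here $f=1$, and $V$ is tangent to $\Gamma$ on $\partial D$ exactly when $W=0$ and $\re(\xi/z)=0$ there. With this boundary condition $\bar\partial$ is onto, and its kernel consists of the M\"obius fields. So $(W,g)$ are independent coordinates modulo M\"obius fields, and by \eqref{second} $\delta^2E$ has the index and nullity of $-L$. Finally, $\delta^2E$ is positive on fields vanishing on $\partial D$, and the harmonic variations form their orthogonal complement.
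\end{proof}

\subsection{Braids and the HOMFLYPT polynomial}
An \emph{$n$-braid} is a continuous map $\beta\colon\R/2\pi\Z\to\C$ with $\beta(t)\ne\beta(t')$ whenever $t\ne t'$ and $e^{int}=e^{int'}$. The curve $(e^{int},\beta(t))$ is a knot in the standard solid torus in $S^3$, and every knot type arises in this way. The writhe $\writhe\beta$ is the linking number of this curve with a small translate in the second factor. A crossing is positive when the difference of the two strands turns counterclockwise.

We normalize $P$ by $a^{-1}P_{L_+}-aP_{L_-}=\mathsf zP_{L_0}$ and $P_{\mathrm{unknot}}=1$. Suppose that knots $K_\pm$ differ at one crossing, whose oriented smoothing has components $K'$ and $K''$. The formula of \cite{LM} for the lowest coefficient of a link gives
\begin{equation}\label{skein}
a^{-1}p_{K_+}-a\,p_{K_-}=(a^{-1}-a)\,a^{2\lk(K',K'')}\,p_{K'}\,p_{K''}.
\end{equation}

\section{Main Counting Theorem}\label{main}

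\begin{theorem}\label{thm}
Let $K\subset S^3$ be a smooth knot, and write $p_K(a)=\sum_dc_da^{2d}$.
\begin{enumerate}
\item[(i)] If $K$ is regular, then it spans finitely many minimal discs in $\h^4$, and
\[
\sum_{d(X)=d}(-1)^{\ind X}=c_d\qquad\text{for every }d\in\Z.
\]
\item[(ii)] Whether or not $K$ is regular, either it spans a minimal disc with a branch point, or for each $d$ with $c_d\ne0$ it spans an immersed minimal disc with $d(X)=d$.
\item[(iii)] Regular knots are open and dense among extreme knots in $\R^4$, and every regular extreme knot $\Gamma$ of the same type as $K$ has $N(\Gamma)=p_K$.
\end{enumerate}
\end{theorem}

In particular, a regular knot spans at least $\sum|c_d|$ minimal discs. For the positive $(2,2k+1)$ torus knot we have $p_K=(k+1)a^{2k}-ka^{2k+2}$. So there are at least $k+1$ discs of even index with $d=k$, and at least $k$ discs of odd index with $d=k+1$.

\section{Invariance of the Count}\label{invariance}

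\subsection{Branch points}
The number $d$ can change only at a branched disc. We show that such discs occur in codimension two. In Euclidean space this is contained in the index theorem of B\"ohme and Tromba \cite{BT}, and a counterpart for ideal boundaries underlies \cite{F}.

\begin{proposition}\label{branch}
Among extreme knots of class $C^{20}$ in $M$, those spanning a branched minimal disc form a closed set, which is covered by the images of countably many Fredholm maps of index at most $-2$.
\end{proposition}

\begin{proof}
The set is closed by (P1). For a parametrized knot $\Gamma$ and an $H^3$ diffeomorphism $\p$ of the circle fixing three chosen points, let $X$ be the harmonic extension of $\Gamma\circ\p$. Since the curvature is nonpositive, $X$ is unique and depends smoothly on its boundary values. Its Hopf differential is holomorphic, with $H^2$ boundary values, and
\[
-2\im(z^2q)=\p'\,\langle X_r,\Gamma'\circ\p\rangle\quad\text{on }\partial D.
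\]
The left side identifies the space of such $q$ with the functions orthogonal to $1$, $\cos\theta$ and $\sin\theta$. At a conformal $X$, the derivative of the right side in $\p$ is a positive function times $|\partial_\theta|$, plus a compact operator. Hence $D_\p q$ is Fredholm of index zero.

Let $X_0$ be a minimal disc with branch points $p_1,\dots,p_k$ of orders $m_1,\dots,m_k$, and let $m=\sum m_i$. For $p_i'$ near $p_i$, let $\Psi(\Gamma,\p,p')$ consist of the vectors $\nabla_z^jX(p_i')\in\C^4$ for $1\le j\le m_i$, together with the class of $q$ modulo polynomials of degree less than $2m$. All nearby minimal discs with the same branching orders lie in $\Psi^{-1}(0)$. The derivative of $\Psi$ in $(\p,p')$ is Fredholm of index
\[
2k-8m+4m\le-2 .
\]
So it suffices to show that the full derivative of $\Psi$ is onto at $X_0$. Its range is closed, and the variations of $\Gamma$ are dense among boundary values. We may therefore use all solutions $V$ of the linearized harmonic map equation.

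By \eqref{second}, $V$ is such a solution exactly when $g$ is holomorphic and $\widehat LW$ equals a fixed multiple of $\re(\bar g\eta)/|e|^2$. Here $\widehat L=|X_z|^2L$ is elliptic, with coefficients that are regular across the $p_i$. With no boundary condition imposed, $\widehat L$ and $\bar\partial$ are onto. So for any holomorphic $g$ we can solve for $W$, and then solve \eqref{dq} for $\xi$.

In doing so, we can prescribe $(\nabla^\perp_z)^jW(p_i)$ and $\partial_z^j\xi(p_i)$ for $0\le j\le m_i$. For $\xi$, add a polynomial. For $W$, add a solution of $\widehat LW=0$. To see that this is enough, suppose that a nontrivial combination of these derivatives annihilates all such solutions. As a distribution, it is then $\widehat L$ of a distribution with zero Cauchy data on $\partial D$. By unique continuation the latter is supported at the $p_i$. The leading symbol of the combination, a nonzero harmonic polynomial, would then be divisible by the symbol of the Laplacian, which is impossible.

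The variation of $\nabla_z^jX(p_i)$ is
\[
\nabla_z^jV(p_i)=(\nabla_z^\perp)^jW+(\partial_z^j\xi)\,e+(\partial_z^j\bar\xi)\,\bar e+\text{lower $z$-derivatives of }W,\xi,\bar\xi .
\]
By \eqref{dq}, $\partial^j_z\bar\xi$ equals $\partial_z^{j-1}g/|e|^2$ plus terms in lower $z$-derivatives of $g$ and $W$. This triangular structure shows that the vectors $\nabla_z^jV(p_i)$ can be prescribed freely. It also shows that if $f$ divides $g$, then we can make them all vanish, while $\delta q=2fg$ is an arbitrary multiple of $f^2$. Thus $D\Psi$ is onto.
\end{proof}

For $K\subset S^3$ and $0<r<1$, the knot $rK$ is extreme in both $\R^4$ and $\h^4$.

\begin{proposition}\label{inv}
Regular knots are dense among extreme knots in $M$. There is a Laurent polynomial $N_K$, depending only on the type of $K$, such that $N(\Gamma)=N_K$ for every regular knot $\Gamma\subset M$ that can be joined to some $rK$ through extreme knots. For the unknot, $N_K=1$.
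\end{proposition}

\begin{proof}
We use White's degree theory \cite{W}. The immersed minimal discs with embedded boundary form a Banach manifold, on which the boundary map is Fredholm of index zero and is regular exactly at the nondegenerate discs. If an open subset of this manifold maps properly to a connected open set of curves, then the sum of $(-1)^{\ind}$ over its part of a fiber is the same for all regular values.

Over the extreme knots that span no branched disc, the boundary map is proper by (P1), and $d$ is locally constant. By Proposition \ref{branch} and Smale's transversality theorem \cite{Sm}, these knots are dense, and any path of extreme knots joining two of them can be perturbed to stay among them. So regular knots are dense, and $N$ is constant on each path component of extreme knots in $M$.

To compare the two spaces, take a regular extreme knot $\Gamma\subset\R^4$ close to $K$. As $r\to0$, the hyperbolic metric near $r\Gamma$, suitably rescaled, converges to the Euclidean one. So $r\Gamma\subset\h^4$ is regular for small $r$, with the same value of $N$. Finally, a round circle in $\R^4$ spans only the flat disc, which is embedded and strictly stable.
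\end{proof}

\subsection{Passage to the ideal boundary}
Let $\mathcal C=\{tx:x\in K,\ 0<t<1\}$. Near $S^3$ we write surfaces as graphs along the spheres $|x|=\text{const}$, and all norms are hyperbolic.

\begin{lemma}\label{collar}
For each $\delta>0$ there is $r_0<1$ with the following property. If $r_0<r\le1$ and $X$ is a minimal disc in $\h^4$ spanning $rK$, then $X$ embeds $\{|X|\ge r_0\}$ as a graph over the corresponding annulus in $\mathcal C$, with $C^3$ norm less than $\delta$.
\end{lemma}

\begin{proof}
The complement of $K$ in $S^3$ contains round balls of a fixed radius tangent to $K$ in every normal direction. The corresponding half-spaces show that each point $x$ of the convex hull of $K$ near $S^3$ lies within distance $O(1-|x|)$ of $\mathcal C$. The curve $rK$, and hence $X$, lies within $O(1-r)$ of that convex hull.

Take discs $X_j$ spanning $r_jK$ and points $x_j$ on them with $|x_j|\to1$, and move $x_j$ to the origin by isometries. Along a subsequence, $\mathcal C$ converges to a totally geodesic plane. The curves $r_jK$ either leave every compact set or converge to a horocycle in this plane. Let $\Pi$ be the plane in the first case, and the horodisc in the second. The discs accumulate only on $\Pi$.

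If points $p_j$ converge to an interior point of $\Pi$, then $\Theta(r_jK,p_j)\to2\pi$. Indeed, in half-space coordinates with $p_j$ at height $y_j$, the part of $r_jK$ at Euclidean distance more than $Ry_j$ contributes $O(1/R)$, and the rest converges to a curve in the plane. The estimate \eqref{area} applies, also for $r_j=1$ by exhaustion. So the discs subconverge as varifolds, and by the constancy theorem the limit is $\Pi$ with multiplicity at most one. The multiplicity is not zero, by monotonicity at $x_j$. Allard's interior and boundary regularity theorems \cite{Al} give smooth convergence with multiplicity one.

Thus near each of its points close to $S^3$, the disc is a single small graph over $\mathcal C$. The projection of $\{|X|\ge r_0\}$ to the annulus is therefore a proper injective local diffeomorphism.
\end{proof}

Suppose now that $X_j$ spans $r_jK$, where $r_j\le1$ and $r_j\to1$. The collars given by Lemma \ref{collar} subconverge smoothly on compact sets. Applying (P1) to the discs cut out by a fixed large sphere, we find that a subsequence converges to a minimal disc $X$ spanning $K$. If $X$ is immersed, then Lemma \ref{collar} shows that $X_j$ is a graph over $\{|X|\le r_j\}$ whose $C^{2,\alpha}$ norm tends to zero, and that $d(X_j)=d(X)$ for large $j$.

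\begin{proposition}\label{ideal}
A regular knot $K\subset S^3$ spans finitely many minimal discs, and $N(K)=N_K$.
\end{proposition}

\begin{proof}
Let $X$ be one of the discs, and let $\Sigma_r=\{|X|\le r\}$. We claim that for $r\le1$ close to $1$,
\begin{equation}\label{uniform}
\|W\|_{C^{2,\alpha}(\Sigma_r)}\le C\|LW\|_{C^{0,\alpha}(\Sigma_r)}
\end{equation}
for normal fields that vanish on $\partial\Sigma_r$, or at infinity if $r=1$. By the Schauder estimates it suffices to bound $\sup|W|$.

Suppose that $r_j\to1$, $\sup|W_j|=1$ and $LW_j\to0$. Outside a compact set we have $|A|^2\le\frac14$, and so $\Delta|W|\ge\frac74|W|-|LW|$. The maxima of $|W_j|$ therefore stay in a compact set, and a subsequence converges to a bounded Jacobi field $W\ne0$. Let $F=\cosh\rho$, with $\rho$ the distance from the origin. At infinity $\Delta F^s=(s^2+s+o(1))F^s$, so $F^{-1}$ and $F^{1/2}$ are supersolutions of $\Delta-\frac74$ there. Hence $|W|\le CF^{-1}+\delta F^{1/2}$ for every $\delta>0$. This gives $W\in L^2$, contrary to nondegeneracy, and proves \eqref{uniform}.

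By \eqref{uniform} with $r=1$, the discs spanning $K$ are isolated. They form a compact set, so there are finitely many. For $r<1$, the knot $rK$ is a graph over $\partial\Sigma_r$ whose norm tends to zero. By \eqref{uniform} and the contraction mapping theorem, there is exactly one minimal disc spanning $rK$ in a fixed small $C^{2,\alpha}$ neighborhood of $\Sigma_r$, and its distance from $\Sigma_r$ tends to zero. The estimate also keeps the Dirichlet eigenvalues of $\Sigma_r$ uniformly away from zero. So this disc is nondegenerate and has the index of $X$.

By the convergence noted above, $rK$ spans no other discs when $r$ is close to $1$. Thus $rK$ is regular, and $N(K)=N(rK)=N_K$.
\end{proof}

\section{Analysis of Thin Braids}\label{thin}

\subsection{Branched covers}
For a smooth $n$-braid $\beta$ and $\e>0$, let
\[
\Gamma_\e(t)=\big(e^{int},\e\beta(t)\big)\in\C^2 .
\]
Given a monotone map $\p\colon\partial D\to\R/2\pi\Z$ of degree one, let $u$ and $v$ be the harmonic extensions of $e^{in\p}$ and $\beta\circ\p$. Put $h=\partial v\,\partial\bar v$, where $\partial=\partial/\partial z$. Then $(u,\e v)$ is a minimal disc exactly when
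\begin{equation}\label{conf}
\partial u\,\partial\bar u+\e^2h=0 .
\end{equation}
For such a disc, the Hopf lemma applied to $|u|^2$ gives $\re(\bar uu_r)>0$ on $\partial D$. So there are no branch points or double points on $\partial D$. Moreover $2z\bar u\,\partial u=\bar uu_r+n\p'$ has positive real part there, so $\partial u$ has exactly $n-1$ zeros in $D$.

A \emph{cover} is a map $\p$ for which $u$ is holomorphic, taken modulo M\"obius transformations. Then $u$ is a Blaschke product of degree $n$. Equivalently, a cover is a branched covering $u\colon S\to\Dbar$ by a closed disc, with a parametrization of $\partial S$ in which $u=e^{int}$. The covers form a manifold $\B_n$ of dimension $2n-2$. A cover is \emph{simple} if $u$ has $n-1$ distinct critical points $p_i$. The critical values $c_i$ are local complex coordinates on the simple covers, and the other covers form finitely many submanifolds of lower dimension.

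Now let $\beta\colon\R/2\pi\Z\to\C$ be any continuous map. A cover is \emph{critical for $\beta$} if $h$ vanishes on the divisor of $\partial u$. At a critical point of a simple cover, use the coordinate $\zeta=\sqrt{u-c_i}$, and set
\[
\lambda_i^+=\partial_{\bar\zeta}v(p_i),\qquad\lambda_i^-=\partial_{\bar\zeta}\bar v(p_i).
\]
A simple cover is critical exactly when $\lambda^+_i\lambda_i^-=0$ for all $i$. By the Poisson formula, with $t$ as the variable of integration, the $\lambda_i^\pm$ are smooth in the cover and bounded linear in $\beta\in C^0$.

\begin{definition}
The map $\beta$ is \emph{generic} if each of its critical covers has the following properties. The cover is simple; for each $i$ exactly one of $\lambda_i^+$ and $\lambda_i^-$ vanishes; and the $n-1$ vanishing functions have invertible differential with respect to $(c_1,\dots,c_{n-1})$. The \emph{sign} of the cover is the sign of the real determinant of this differential. We write $k_\pm$ for the number of indices $i$ with $\lambda_i^\pm=0$.
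\end{definition}

\begin{lemma}\label{generic}
Let $\beta$ be continuous, and let $O$ be a nonempty open subset of the circle. Then $\beta+b$ is generic for a residual set of smooth functions $b$ supported in $\overline O$.
\end{lemma}

\begin{proof}
By varying $b$ we can prescribe any finite jets of $\partial v$ and $\partial\bar v$ at finitely many points. Otherwise some combination of derivatives of the Poisson kernel, a nonzero rational function, would vanish on an arc.

A cover is critical when the divisor of $\partial u$ is a sum of two divisors, with $\partial v$ vanishing on one and $\partial\bar v$ on the other. For each way of splitting, these are $2n-2$ real equations, transverse in $b$. By Sard's theorem they generically have only nondegenerate solutions among simple covers, and none on the strata of lower dimension. The condition $\lambda_i^+=\lambda_i^-=0$ adds two independent equations, so it generically does not occur.
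\end{proof}

\subsection{Blow-up analysis}\label{blowup}
We consider sequences $\p_j$ of the following two kinds.
\begin{itemize}
\item[(A)] The map $\beta$ is a smooth braid, $0<\e_j\to0$, and $\p_j$ solves \eqref{conf} with $\e=\e_j$.
\item[(B)] We have $\e_j=0$, the $\p_j$ are critical covers for $\beta_j$, and $\beta_j\to\beta$ uniformly. The limit $\beta$ is a braid, except possibly for one pair of parameters $t_1,t_2$ with $e^{int_1}=e^{int_2}$ and $\beta(t_1)=\beta(t_2)$.
\end{itemize}
In both cases $X_j=(u_j,\e_jv_j)$ is conformal, and $h_j$ vanishes at the $n-1$ zeros of $\partial u_j$, counted with multiplicity. We refer to these simply as the \emph{zeros}, and we pass to subsequences without comment.

A \emph{frame} is a sequence of M\"obius reparametrizations of the $\p_j$. By Helly's theorem, in any frame $\p_j$ converges to a monotone map $\p_\infty$ at the continuity points of the latter. Then $u_j$ and $v_j$ converge in $D$ to the harmonic extensions $u_\infty$ and $v_\infty$ of $e^{in\p_\infty}$ and $\beta\circ\p_\infty$.

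By \eqref{conf}, $u_\infty$ is holomorphic or antiholomorphic. Its boundary values are unimodular and of bounded variation, hence essentially continuous by the theorem of F.~and M.~Riesz. Since $\p_\infty$ is nondecreasing, $u_\infty$ is a Blaschke product, of degree $k\ge0$. Each jump of $\p_\infty$ therefore has size $2\pi l/n$ with $l$ a positive integer. We call the point of the jump a \emph{node} of \emph{weight} $l$. Then
\begin{equation}\label{weights}
k+\sum_{\text{nodes}}l=n .
\end{equation}
The frame is \emph{principal} if $k\ge1$, a \emph{ghost} if $k=0$ and there are at least two nodes, and \emph{trivial} otherwise. A zero \emph{lies in} the frame if it converges to a point of $D$.

\begin{lemma}\label{boundary}
In a principal frame, $\p_j$ converges smoothly away from the nodes. In any frame, a zero that does not lie in the frame converges to a node. No zero lies in a trivial frame.
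\end{lemma}

\begin{proof}
Suppose first that the frame is not trivial. Let $\rho_j$ be the maximum of $|X_j-X_j(0)|$ on $\{|z|\le\frac12\}$, and put $Y_j=(X_j-X_j(0))/\rho_j$. By \eqref{area}, the area of $\{|Y_j|\le R\}$ is at most $CR^2$. Hence the function $\min\{1,\log^+|Y_j|/\log R\}$, which vanishes for $|z|\le\frac12$, has Dirichlet integral at most $C/\log R$.

Take a boundary point that is not a node, and an arc around it on which $\p_j$ varies by less than $\pi/2n$. If $R$ is large, the Dirichlet bound provides two radii, ending in this arc on either side of the point and at a definite distance from it, on which $|Y_j|\le R$. Since $\p_j$ is monotone, $|Y_j|\le CR$ on the arc between them. By the maximum principle the same bound holds in the sector, and so the energy there is bounded. Using circles as well as radii, we bound $Y_j$ on compact subsets of $D$ in the same way. By (P2), $Y_j$ converges smoothly away from the nodes, to a nonconstant conformal map. Let $U$ be its first component. It suffices to show that $\partial U\ne0$ on the boundary arcs between the nodes.

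In a principal frame this holds because a Blaschke product has no critical point on $\partial D$. In a ghost frame $\rho_j\to0$. After rotating so that $u_j(0)>0$, we have $U=\text{const}-y+ix$, where $y\ge0$ vanishes on the arcs and $x$ is nondecreasing on them. Also
\[
(\partial x)^2+(\partial y)^2+\mu^2h_\infty=0,\qquad\mu=\lim\e_j/\rho_j .
\]
Here $\mu=0$ in case (B), and $\mu$ is finite in case (A) because $v_\infty$ is not constant.

Suppose that $y\equiv0$. Then $\mu>0$, so we are in case (A), and $v_\infty$ jumps by some $w\ne0$ at a node. In a half-plane coordinate centered there, $h_\infty\sim-|w|^2/(4\pi^2z^2)$, and so $x\sim\pm(\mu|w|/\pi)\log|z|$. This function cannot be nondecreasing on both sides of the node. Hence $y>0$ in $D$, and the Hopf lemma gives $\re(2z\,\partial U)=x_\theta-y_r>0$ on the arcs.

Finally, suppose that in a trivial frame a zero $z_j$ stays away from the node. Then $\p_j$ converges to a constant $t$ in harmonic measure as seen from $z_j$. Change to a half-plane frame in which $|z_j|=1$ and the set where $|\p_j-t|<\pi/4n$ is the positive real axis. In this frame $z_j\to1$. There is no node on the positive axis, and $\p_\infty(1)=t$, whereas $\p_\infty\ne t$ on the negative axis. So the new frame is not trivial, and we contradict the first part of the proof.
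\end{proof}

We now count zeros. Exactly $k-1$ of them lie in a principal frame. In a ghost frame, $v_\infty$ has piecewise constant boundary values, with jumps at $m_0$ of the nodes. We call the frame \emph{exceptional} if $m_0=0$. This can happen only in case (B), when there are two nodes and $\p_\infty$ takes just the values $t_1$ and $t_2$. Otherwise $m_0\ge2$, and $h_\infty\,dz^2$ extends by reflection to a quadratic differential on the sphere with $m_0$ double poles. Its $2m_0-4$ zeros are placed symmetrically. By Hurwitz's theorem,
\begin{equation}\label{ghost}
\text{at most $m_0-2$ zeros lie in a ghost frame that is not exceptional.}
\end{equation}

\begin{lemma}\label{tree}
Let $b$ be a node of weight $l$ in a frame that is not trivial. Suppose that $Z$ zeros converge to $b$, and that none of them lies in an exceptional frame. Then $Z\le l-1$. If $Z=l-1\ge1$ and $v_\infty$ does not jump at $b$, then these zeros all lie in one principal frame of degree $l$.
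\end{lemma}

\begin{proof}
We use induction on $Z$, and may assume $Z\ge1$. Work in the half-plane with $b=0$. Take the smallest half-disc centered on the real axis that contains the $Z$ zeros, and rescale it to unit size. In the new frame these zeros stay bounded and do not all converge to the same real point. The other zeros tend to $\infty$.

Let the new frame have degree $k$ and $\nu$ finite nodes, of weights $l_1,\dots,l_\nu$. Put $l'=k+\sum l_i$. Then $l'\le l<n$, so $\infty$ is a node, and the frame is not trivial by Lemma \ref{boundary}. By induction, at most $l_i-1$ zeros converge to the $i$th node.

If the frame is principal, then
\[
Z\le k-1+\sum(l_i-1)=l'-1-\nu .
\]
Equality $Z=l-1$ forces $\nu=0$ and $k=l$.

If the frame is a ghost, then either a zero lies in it or $\nu\ge2$. In both cases it is not exceptional, so \eqref{ghost} gives
\[
Z\le m_0-2+l'-\nu\le l'-1,
\]
since $m_0\le\nu+1$. Equality $Z=l-1$ requires $l'=l$ and a jump of $v_\infty$ at every node, including $\infty$. But if $l'=l$, then the two limits of $\p_\infty$ at $\infty$ are the two limits at $b$ in the original frame. So $v_\infty$ would have to jump at $b$.
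\end{proof}

\begin{proposition}\label{compact}
If no zero lies in an exceptional frame, and in particular if $\beta$ is a braid, then in a suitable frame $\p_j$ subconverges smoothly to a cover that is critical for $\beta$.
\end{proposition}

\begin{proof}
Normalize $\p_j$ to take the values $0$, $1$ and $2$ at three fixed points. This frame is not trivial; let it have $\nu$ nodes. If it is a ghost, then at most $\nu-2$ zeros lie in it. Lemma \ref{tree} and \eqref{weights} then bound the total number of zeros by $(\nu-2)+(n-\nu)=n-2$, which is false. So the frame is principal, and the same count gives $n-1\le n-1-\nu$. Hence there are no nodes, and Lemma \ref{boundary} gives smooth convergence. The limit is critical by Hurwitz's theorem.
\end{proof}

\subsection{Reduction to branched covers}
By Proposition \ref{compact}, a generic braid has finitely many critical covers. Define
\[
\n(\beta)=\sum_{\text{critical covers}}(\text{sign})\,a^{k_--k_+}.
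\]
By the same proposition and the implicit function theorem, genericity and the value of $\n$ persist under uniformly small changes of the braid.

\begin{proposition}\label{reduce}
If a generic braid $\beta$ represents $K$, then $N_K=a^{\writhe\beta}\,\n(\beta)$.
\end{proposition}

\begin{proof}
We may assume that $\beta$ is smooth. The minimal discs spanning $\Gamma_\e$ are the critical points, among $H^3$ diffeomorphisms $\p$ modulo M\"obius transformations, of
\[
E_\e(\p)=n\pi+2\int_D|\bar\partial u|^2+\e^2F(\p),\qquad F=\frac12\int_D|\nabla v|^2 .
\]
At a cover, the Hessian of $E_0$ is $4\int|\bar\partial\,\delta u|^2$. It is Fredholm and nonnegative, and its kernel is the tangent space of $\B_n$. Lyapunov--Schmidt reduction near a point of $\B_n$ therefore replaces $E_\e$ by a function on $\B_n$ with the same critical points, indices and nullities. This function equals $n\pi+\e^2F+O(\e^4)$ in $C^2$.

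We compute the gradient of $F$ at a simple cover. Write a variation as $\delta\p=\p'\psi$, so that $iz\psi=\delta u/u'$ on $\partial D$. Since $\langle v_r,v_\theta\rangle=-2\im(z^2h)$, the residue theorem gives
\[
\delta F=\int_{\partial D}\langle v_r,v_\theta\rangle\,\psi\,d\theta
=2\im\oint\frac{h\,\delta u}{u'}\,dz
=4\pi\re\sum_i\frac{h(p_i)}{u''(p_i)}\,\delta c_i .
\]
In the coordinates $c_i$, the gradient thus has components $2\pi\lambda_i^+\lambda_i^-$. Multiplication by a nonzero complex number preserves orientation. So each critical cover is a nondegenerate critical point of $F$, and its sign is $(-1)^{\ind}$.

Together with case (A) of Proposition \ref{compact}, this shows that for small $\e$ the minimal discs spanning $\Gamma_\e$ correspond bijectively to the critical covers. They are immersed, because $du$ is invertible away from the $p_i$ and $dv$ is invertible near them. By Lemma \ref{index} they are nondegenerate, and $(-1)^{\ind X}$ is the sign of the cover.

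It remains to find $d(X)$. By interpolating between the two boundary parametrizations, we deform $X$ through immersions to the map $(u,\e v)$ of the critical cover. The intersection number of this map with a small translate by $(0,\delta)$ is $\writhe\beta$. It is also $2d$ plus the signed number of zeros of the normal part of the constant vector $(0,1)$. These zeros are the points $p_i$. Near $p_i$ the surface is a graph over the $v$-plane, with $u=c_i+\zeta^2$, and the normal part is a nonzero multiple of $\zeta$ to first order, read in the $u$-plane. The identification of the normal plane with the $u$-plane preserves orientation if $\lambda_i^+=0$ and reverses it if $\lambda_i^-=0$. Hence
\[
2d(X)=\writhe\beta-k_++k_- .
\]
So $\Gamma_\e$ is regular, and $N(\Gamma_\e)=a^{\writhe\beta}\n(\beta)$. Finally, $\Gamma_\e$ is a smooth limit of knots on the ellipsoids $|u|^2+\delta|v|^2=1$ as $\delta\to0$. These knots can be deformed through extreme knots to the unit sphere, so $N(\Gamma_\e)=N_K$.
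\end{proof}

\section{Boundary Gluing and the Skein Relation}\label{gluing}

Fix a crossing of an $n$-braid representing a knot. We realize the crossing change by a smooth family $\beta_s$, $|s|\le1$, of maps that are braids for $s\ne0$. The map $\beta_0$ has exactly one coincidence $\beta_0(t_1)=\beta_0(t_2)$, where $t_2-t_1=2\pi l/n$ and $1\le l\le n-1$. The function
\[
w(x,s)=\beta_s(t_1+x)-\beta_s(t_2+x)
\]
has a nondegenerate zero at $(0,0)$. We arrange that the crossing is positive for $s>0$. Then the winding of $w(\cdot,s)$ across $x=0$ increases by one as $s$ passes through zero.

The restrictions of $\beta_0$ to $[t_1,t_2]$ and $[t_2,t_1+2\pi]$ close up to an $l$-braid $\beta'$ and an $(n-l)$-braid $\beta''$. These represent the components $K'$ and $K''$ of the smoothing. By Lemma \ref{generic}, after a small perturbation supported away from $t_1$ and $t_2$, we may assume that $\beta_0$, $\beta'$ and $\beta''$ are all generic.

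\subsection{The boundary connected sum}
Let $S'\in\B_l$ and $S''\in\B_{n-l}$ be simple covers, with boundaries parametrized by these two closed-up intervals. For small $x$ and small $\tau>0$, put
\[
c=(1-\tau)e^{in(t_1+x)} .
\]
Lift the radial segment from $c$ to $\partial D$ to the sheet of $S'$ through the boundary point $t_1+x$, and to the sheet of $S''$ through $t_2+x$. Cut along the two lifts and glue crosswise. The result is a simple cover $S'\#_cS''\in\B_n$. Its critical values are those of $S'$, those of $S''$, and $c$. As $\tau\to0$, the neck joining the summands moves out to the boundary.

\begin{lemma}\label{neck}
Consider the functions $\lambda_i^\pm$ of $S'\#_cS''$ for the data $\beta_s$.
\begin{enumerate}
\item[(i)] At the critical points inherited from $S'$ and $S''$, they extend continuously to $\tau=0$. At $\tau=x=s=0$ they equal the corresponding functions for $\beta'$ and $\beta''$.
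\item[(ii)] At the critical point over $c$, the functions $\sqrt\tau\,\lambda^+$ and $\sqrt\tau\,\lambda^-$ extend continuously to $\tau=0$. Their values there are $\gamma(x)\,w(x,s)$ and $\gamma(x)\,\overline{w(x,s)}$, where $\gamma$ is continuous and nowhere zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $v$ are uniformly bounded. As $\tau\to0$, they subconverge away from the slit to bounded harmonic functions on $S'$ and $S''$. Except at one point of each boundary, the limits take the values of $\beta_s$ on $[t_1+x,t_2+x]$ and on the complementary arc. This determines them, and proves (i).

On the two sheets that meet the slit, write $u=e^{in(t_1+x)}(1+i\tau\omega)$. In the coordinate $\omega$, these sheets converge to the double cover of the upper half-plane branched at $\omega=i$, which is conformally a strip. The boundary values converge to $\beta_s(t_1+x)$ on one edge and to $\beta_s(t_2+x)$ on the other. Hence $v$ converges to $\beta_s(t_2+x)+w(x,s)\chi$, where $\chi$ is the affine function on the strip with edge values $1$ and $0$. The function $\chi$ is real and $d\chi$ has no zero. Since $\zeta^2=i\tau e^{in(t_1+x)}(\omega-i)$, part (ii) follows.
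\end{proof}

The next lemma shows that critical covers degenerate in no other way.

\begin{lemma}\label{wall}
Let $\p_j$ be critical covers for $\beta_j$, where $\beta_j\to\beta_0$ uniformly. After passing to a subsequence, either they converge to a critical cover for $\beta_0$, or they have the form $S_j'\#_{c_j}S_j''$. In the second case $x_j,\tau_j\to0$, and $S_j'$ and $S_j''$ converge to critical covers for $\beta'$ and $\beta''$.
\end{lemma}

\begin{proof}
By Proposition \ref{compact}, we may assume that some zero lies in an exceptional frame. We first show that only one does.

Choose half-plane coordinates with $\p_j(0)=\frac12(t_1+t_2)$ and $\p_j(\infty)=\p_j(0)+\pi$. In an exceptional frame these two points converge to the two nodes, so the frame is given by dilations. Let $z_j$ and $z_j'$ be zeros lying in exceptional frames, with $|z_j'|\le|z_j|$. For every $C$, monotonicity shows that the variation of $\p_j$ on $\pm[\,|z_j'|/C,\,C|z_j|\,]$ tends to zero.

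Now $n\p_j'(x)=\sum2\im\alpha/|x-\alpha|^2$, summed over the zeros $\alpha$ of the Blaschke product $u_j$. So each $\alpha$ satisfies $|\alpha|/|z_j'|\to0$ or $|\alpha|/|z_j|\to\infty$. For $|z_j'|/C\le|z|\le C|z_j|$ it follows that
\[
\frac{u_j'}{2iu_j}=\sum_\alpha\frac{\im\alpha}{(z-\alpha)(z-\bar\alpha)}
=(1+o(1))\frac{\mu_j}{z^2}+(1+o(1))\nu_j ,
\]
with $\mu_j,\nu_j>0$. By Rouch\'e's theorem this function has only one zero in the upper half of the annulus, and that zero is simple.

The other $n-2$ zeros converge to the two nodes of the exceptional frame. These have weights $l$ and $n-l$, and $v_\infty$ jumps at neither. So equality holds in Lemma \ref{tree} at both nodes. The zeros therefore lie in principal frames of degrees $l$ and $n-l$, whose limits are critical covers for $\beta'$ and $\beta''$. (A summand of degree one carries no zeros, and $\B_1$ is a point.)

Exactly one critical value $c_j$ approaches $\partial D$, and it tends to $e^{int_1}$. The two lifts of the radial slit from its critical point end on the two arcs of the exceptional frame, at parameters tending to $t_1$ and $t_2$. Cutting along these lifts and closing up the two pieces gives $S_j'$ and $S_j''$. Over compact subsets of $D$ these agree with the pieces of the cover seen in the two principal frames, and they have no other branching. So they converge as claimed.
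\end{proof}

\subsection{The skein relation}

\begin{proposition}\label{jump}
Let $\beta_\pm$ be generic braids sufficiently close to $\beta_{\pm\delta}$, where $\delta>0$ is small. Then
\[
\n(\beta_+)-\n(\beta_-)=(a^{-1}-a)\,\n(\beta')\,\n(\beta'').
\]
\end{proposition}

\begin{proof}
Fix critical covers $S_0'$ and $S_0''$ for $\beta'$ and $\beta''$. Let $U\subset\C^{n-2}$ be a small closed neighborhood of their critical values. Consider the box of covers $S'\#_cS''$ parametrized by
\[
\Omega=U\times\{|x|\le x_0,\ 0<\tau\le\tau_0\},
\]
oriented by the complex coordinates. Let $\sigma\colon\Omega\to\C^{n-2}$ consist of those functions $\lambda_i^\pm$ that vanish at $S_0'$ and $S_0''$. By Lemma \ref{neck}, the complementary functions have no zeros if the box and $|s|$ are small. So the critical covers in $\Omega$ are the zeros of the two maps
\[
\sigma_s^\pm=\big(\sigma,\sqrt\tau\,\lambda^\pm\big)\colon\Omega\to\C^{n-1},
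\]
where $\lambda^\pm$ belongs to the neck. These maps extend continuously to $\tau=0$. On that face, their only zero is the pair $(S_0',S_0'')$ with $x=s=0$.

Hence for small $\tau_0$ and $|s|$ there are no zeros over $\partial U$ or on the faces $|x|=x_0$. Since $\beta_0$ has only countably many critical covers, we can choose $\tau_0$ so that none lies on the face $\tau=\tau_0$. This remains true for $|s|\le\delta$ if $\delta$ is small.

The degrees of $\sigma^\pm_\delta$ and $\sigma^\pm_{-\delta}$ on $\Omega$ are therefore defined, and they differ only through the face $\tau=0$. By Lemma \ref{neck}, on this face the family is homotopic to the product of $\sigma|_{x=s=0}$ with $w$ in the case of $\sigma^+$, and with $\bar w$ in the case of $\sigma^-$. The homotopy creates no zeros on the boundary. In the $c$-plane, the oriented boundary runs along $\tau=0$ with $x$ increasing. The winding of $w$ along this arc increases by one, and that of $\bar w$ decreases by one. Thus
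\[
\deg\sigma_\delta^\pm-\deg\sigma^\pm_{-\delta}=\pm\operatorname{sign}(S_0')\operatorname{sign}(S_0'').
\]

Replacing $\beta_{\pm\delta}$ by nearby generic braids does not change these degrees, which then count critical covers with their signs. A zero of $\sigma^+$ has the numbers $k_\pm$ of the two summands added together, with one more in $k_+$. A zero of $\sigma^-$ has one more in $k_-$ instead. So the box contributes $a^{-1}-a$ times the product of the terms of $S_0'$ and $S_0''$ to $\n(\beta_+)-\n(\beta_-)$.

We choose disjoint boxes for the finitely many pairs $(S_0',S_0'')$. By Lemma \ref{wall}, $\beta_0$ has finitely many critical covers outside them. Each of these persists, with the same sign and the same $k_\pm$, for all nearby data. The lemma also shows that nearby data have no other critical covers outside the boxes. These covers contribute equally to $\n(\beta_+)$ and $\n(\beta_-)$, and the formula follows.
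\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $K_\pm$ be the knots represented by $\beta_\pm$. We have
\[
\writhe\beta_\pm=\writhe\beta'+\writhe\beta''+2\lk(K',K'')\pm1 .
\]
So Propositions \ref{reduce} and \ref{jump} show that $N_K$ satisfies \eqref{skein} at every crossing of a braid.

We prove $N_K=p_K$ by induction on the number of strands. Crossing changes turn any braid representing a knot into one representing the unknot, for which both polynomials equal $1$. At each change, $K'$ and $K''$ are represented by braids with fewer strands. So \eqref{skein} and the inductive hypothesis carry the equality back to $K$.

Part (i) now follows from Proposition \ref{ideal}. Part (iii) follows from Proposition \ref{inv}, since a strictly convex domain in $\R^4$ can be deformed to a ball through strictly convex domains.

For (ii), suppose that $K$ spans no branched disc and that $c_d\ne0$. By the convergence noted after Lemma \ref{collar}, $rK\subset\h^4$ spans no branched disc when $r$ is close to $1$. Every regular knot near $rK$ spans a disc with self-intersection number $d$. Such knots are dense, so by (P1) the knot $rK$ spans such a disc too. Letting $r\to1$ gives the required disc spanning $K$.
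\end{proof}

\section{Conclusions}\label{concl}

The two terms of the factor $a^{-1}-a$ in \eqref{skein} have a geometric meaning. For a thin braid, they count the two ways in which a pair of minimal discs can be joined at the boundary, according to whether the neck is holomorphic or antiholomorphic to first order. Theorem \ref{thm} also turns $p_K$ into an existence criterion: each nonzero coefficient produces minimal discs with a prescribed self-intersection number and parity of index, for every regular curve in the knot type.

The remaining coefficients of $P_K$ should count surfaces of positive genus. The boundary connected sum of Section \ref{gluing} makes sense for covers of any genus, but two other parts of the argument use discs in an essential way. In (P1) we need that no neck can pinch off in the interior, and in \eqref{ghost} we count the zeros of a quadratic differential on a sphere. A proof of the full conjecture would have to replace both.

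\end{document}
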